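# Elliptic stochastic quantization of $P(\varphi)_2$: the accuracy of dimensional reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wick-ordered equation $(m^2-\Delta)\phi+\lambda{:}P'(\phi){:}=\xi$ on $\mathbb R^4$, with $\xi$ a white noise and without any cut-off. The Parisi–Sourlas conjecture asserts that the restriction of a solution to a plane has the law of the $P(\varphi)_2$ field. We prove that at weak coupling this holds for all solutions simultaneously, up to an error $\exp(-\exp(c\lambda^{-2/(p-1)}))$, where $p=\deg P'$. We also prove that this order cannot be improved. For every coupling and every mass, the equation almost surely has distinct maximal and minimal solutions, and at weak coupling their mean distance has the same doubly exponential order. Thus uniqueness, left open by Gubinelli and Hofmanová, fails even at large mass, and the conjecture is false as an identity for all solutions. The main tool is a dimension-free stability estimate for dimensional reduction with non-convex potentials.

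**A.M.S. subject classification:** 60H17, 81T08, 82B44.

**Keywords:** stochastic quantization, dimensional reduction, elliptic SPDEs, $P(\varphi)_2$ model, non-uniqueness.

## 1 Introduction

Stochastic quantization represents a Gibbs measure by the solution of a stochastic equation. In the scheme of Parisi and Wu [21] the equation is parabolic and has one extra variable. Parisi and Sourlas [19, 20] proposed an elliptic scheme with two extra variables. If $\xi$ is a white noise on $\mathbb R^2\times\mathbb R^d$ and
$$(m^2-\Delta)\phi+V'(\phi)=\xi,$$
then the trace $\phi(0,\cdot)$ should be distributed according to
$$\exp\Big(-4\pi\int_{\mathbb R^d}\tfrac12|\nabla f|^2+\tfrac{m^2}2f^2+V(f)\Big)\mathcal Df .$$
This is *dimensional reduction*. For $V=0$ it amounts to the identity
$$\int_{\mathbb R^2}\frac{dk}{(2\pi)^2\,(|k|^2+m^2+|\eta|^2)^{2}}=\frac1{4\pi(m^2+|\eta|^2)}.$$

Klein, Landau and Perez [14] proved the reduction for a regularized supersymmetric integral. Albeverio, De Vecchi and Gubinelli [1] connected it with the equation when $d=0$, and removed the spatial cut-off for convex potentials. For $d=2$ the reduction is known for the exponential and sinh-Gordon interactions in suitable ranges of the charge [2, 4]. Renormalization preserves convexity in those models.

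The conjecture was made for polynomial interactions, and there Wick ordering destroys convexity at every coupling. Gubinelli and Hofmanová [13] constructed solutions of the cubic equation on $\mathbb R^4$ and $\mathbb R^5$ as a step towards the conjecture. They left uniqueness open, suggesting that it either fails or holds only at large mass. In [2] a weighted form of the reduction is given for some weak solutions on $\mathbb R^2\times\mathbb T^2$, with a cut-off interaction. Uniqueness and the removal of the cut-offs are listed there as open problems. We know of no earlier result that relates the law of a solution on $\mathbb R^4$ to the $P(\varphi)_2$ measure.

We address both problems for $d=2$, under the following assumption.

**Hypothesis P.** We have $m>0$ and $\lambda>0$, and $P$ is a real polynomial whose derivative is monic of odd degree $p\ge3$. We set $\gamma:=2/(p-1)$.

The $\Phi^4$ model is the case $P(t)=t^4/4$, for which $\gamma=1$. By rescaling space, small $\lambda$ is equivalent to large $m$. Our equation is
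$$(m^2-\Delta)\phi+\lambda{:}P'(\phi){:}=\xi,\qquad z=(x,y)\in\mathbb R^2\times\mathbb R^2. \tag{1}$$
Let $X=(m^2-\Delta)^{-1}\xi$ and let $X^{:k:}$ be its Wick powers. As in [10, 13], a *solution* is a distribution $\phi=X+v$ such that
$$(m^2-\Delta)v+\lambda{:}P'(X+v){:}=0,\qquad {:}P'(X+v){:}\;:=\sum_{k=0}^p\frac1{k!}X^{:k:}P^{(k+1)}(v). \tag{2}$$
We take $v$ locally Lipschitz. By elliptic regularity this is automatic if $v$ is locally Hölder continuous. Nothing is assumed at infinity. We write $\mathrm{Sol}(\xi)$ for the set of all solutions. A *weak solution* is a random pair $(\xi,\phi)$ with $\phi\in\mathrm{Sol}(\xi)$ almost surely. It is *strong* if $\phi$ is a measurable function of $\xi$.

Next we describe the Gibbs measure. For an integer $R\ge10$ let $\mathbb T_R=\mathbb R^2/(R\mathbb Z)^2$. Let $\Pi_M$ be the projection of $L^2(\mathbb T_R)$ onto the frequencies $|\eta|\le M$, and let $E_M$ be its range. Put $A=m^2-\Delta_y$, $\|f\|_A^2=\langle f,Af\rangle$ and $P_\sigma=e^{-\sigma\partial^2/2}P$. Let $\nu_{R,M}$ be the probability measure on $E_M$ with density proportional to $e^{-4\pi S}$, where
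$$S(f)=\tfrac12\|f\|_A^2+\lambda\int_{\mathbb T_R}P_{\sigma_M}(f),\qquad \sigma_M=\frac1{4\pi R^2}\sum_{|\eta|\le M}\frac1{m^2+|\eta|^2}. \tag{3}$$
By Nelson's theorem [23], $\nu_{R,M}$ converges weakly in $H^{-1}(\mathbb T_R)$ to a measure $\nu_R$ as $M\to\infty$. A *$P(\varphi)_2$ measure* is a weak limit point of $\nu_R$ in $H^{-1}_{\rm loc}(\mathbb R^2)$ as $R\to\infty$. For small $\lambda$ this is the model of Glimm, Jaffe and Spencer [12], but we shall not use the cluster expansion.

Constants $c,C>0$ depend only on $m$ and $P$, and a subscript indicates further dependence. Our main result is the following.

**Theorem 1.** *Assume Hypothesis P. The family $(\nu_R)$ is tight. For every limit point $\nu$ there is a coupling of $\xi$ with a field $\Phi$ of law $\nu$ such that, almost surely, $\Phi-\phi(0,\cdot)\in H^1_{\rm loc}(\mathbb R^2)$ for all $\phi\in\mathrm{Sol}(\xi)$.*

*There are $\lambda_0,c>0$ such that, for $\lambda\le\lambda_0$, the coupling can be chosen to satisfy*
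$$\mathbb E\sup_{\phi\in\mathrm{Sol}(\xi)}\|\Phi-\phi(0,\cdot)\|_{L^2(Q)}^2\le\exp\big(-\exp(c\lambda^{-\gamma})\big)$$
*for every unit square $Q\subset\mathbb R^2$.*

The error is smaller than $\exp(-\lambda^{-k})$ for every $k$. The next theorem shows that it is nevertheless present.

**Theorem 2.** *Assume Hypothesis P. Almost surely $\mathrm{Sol}(\xi)$ has a least element $\phi_-$ and a greatest element $\phi_+$. They are strong solutions, covariant under the Euclidean group of $\mathbb R^4$. For every $\lambda>0$, almost surely, the continuous function $\phi_+-\phi_-$ is strictly positive everywhere. For $\lambda\le1$,*
$$\mathbb E(\phi_+-\phi_-)(0)\ge\exp\big(-\exp(C\lambda^{-\gamma})\big).$$

**Corollary 3.** *Fix $g\in C_c^\infty(\mathbb R^2)$ with $g\ge0$ and $\int g=1$, and let $\Phi$ have law $\nu$. Let $\mathfrak d(\lambda)$ be the supremum, over all weak solutions, of the Wasserstein-$1$ distance between the laws of $\langle\phi(0,\cdot),g\rangle$ and $\langle\Phi,g\rangle$. For all small $\lambda$,*
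$$c\lambda^{-\gamma}\le\log\log\frac1{\mathfrak d(\lambda)}\le C\lambda^{-\gamma}.$$
*If $P$ is even, then for every $\lambda>0$ neither $\phi_+(0,\cdot)$ nor $\phi_-(0,\cdot)$ has law $\nu$.*

**Remark 4.** Theorem 1 covers every rule for selecting a solution, such as minimizing the energy. We do not decide whether some specially selected solution satisfies the reduction exactly. We do not match the constants $c$ and $C$, and we do not treat the equation on $\mathbb R^5$.

Both theorems reflect one mechanism. Wick ordering up to frequency $N$ lowers the second derivative of the potential by an amount of order $\lambda(\log N)^{1/\gamma}$. The mass compensates for this as long as $\log N\ll\lambda^{-\gamma}$. Convexity is then lost only if the frequencies above $N$ are atypical, which has probability at most $\exp(-N^c)$. Conversely, suppressing the frequencies below $N$ has probability at least $\exp(-N^C)$, and produces a non-convex potential when $\log N\gg\lambda^{-\gamma}$.

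This splitting of frequencies goes back to Nelson's proof of stability [23]. That atypical noise can imitate a change of the renormalization constant is known from support theorems [9, 24]; see [6] for a related effect in the parabolic equation. Sobolev couplings of $P(\varphi)_2$ with the free field were obtained by other methods in [5]. The ingredient we believe to be new is Theorem 11. It bounds the error in dimensional reduction by the extent to which the tangent plane to the action, at the value of the solution, fails to be a supporting plane.

**Plan.** Section 2 constructs the extremal solutions. Section 3 proves the stability estimate in finite dimension, and Section 4 verifies its hypothesis for Wick polynomials. Section 5 removes the cut-offs and proves Theorem 1. Section 6 completes the proofs of Theorem 2 and Corollary 3. The appendix proves the case of the convex reduction theorem of [1] that we use.

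## 2 The elliptic SPDE

### 2.1 Notation and Wick powers

Fix $\kappa=(p+1)^{-2}$ and write $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$. On an open set we use restrictions, with the quotient norm. We need the standard estimates [3, 16]
$$\|ag\|_{\mathcal C^{-\kappa}}\lesssim\|a\|_{\mathcal C^{-\kappa}}\|g\|_{\mathcal C^{1/2}},\qquad |\langle a,g\rangle|\lesssim\|a\|_{\mathcal C^{-\kappa}}\|g\|_{L^1}^{1-\kappa}\|g\|_{W^{1,1}}^{\kappa}, \tag{4}$$
and
$$\|a(z_0+\ell\,\cdot)\|_{\mathcal C^{-\kappa}}\lesssim\ell^{-\kappa}\|a\|_{\mathcal C^{-\kappa}},\qquad 0<\ell\le1. \tag{5}$$
Every $a\in\mathcal C^{-\kappa}$ has the form $b_0+\operatorname{div}b$ with $b_0,b\in\mathcal C^{1-\kappa}$. The Schauder theory and the Harnack inequality of [11, Chapter 8] therefore apply to equations with such data and coefficients.

From now on $Q$ ranges over unit squares with integer corners, unless stated otherwise. Let $Q^*$ be the concentric open square of side $3$, and put $[a]_Q=\|a\|_{\mathcal C^{-\kappa}(Q^*)}$.

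Let $\Lambda=[0,R)^2$ and $d(Q)=\operatorname{dist}(Q,\partial\Lambda)$. Let $\xi^R$ be the restriction of $\xi$ to $\mathbb R^2\times\Lambda$, extended periodically in $y$. Set
$$Z=Z_\infty=(m^2-\Delta)^{-1}\xi^R,\qquad Z_M=\Pi_MZ.$$
The variance of $Z_M(z)$ is $\sigma_M$. We also split $X=X_{\le N}+X_{>N}$ according to the modulus of the frequency in $\mathbb R^4$. Each Gaussian field is Wick ordered with respect to its own covariance.

**Lemma 5.** *The maps $x\mapsto X^{:k:}(x,\cdot)$ have continuous versions with values in $\mathcal C^{-\kappa}_{\rm loc}(\mathbb R^2)$. There is $a>0$ such that the following bounds hold in $L^q(\mathbb P)$, uniformly in $q\ge2$, $1\le k\le p$, $R$, $1\le N\le M\le\infty$, $Q\subset\overline\Lambda$, and unit balls $B\subset\mathbb R^4$.*

1. *$\|X^{:k:}\|_{\mathcal C^{-\kappa}(B)}$, $[X^{:k:}(0,\cdot)]_Q$ and $[Z_M^{:k:}(0,\cdot)]_Q$ are $O(q^{p/2})$.*
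2. *$[(Z_M^{:k:}-Z_N^{:k:})(0,\cdot)]_Q$ and $\|X_{>N}^{:k:}\|_{\mathcal C^{-\kappa}(B)}$ are $O(q^{p/2}N^{-a})$.*
3. *$[(Z^{:k:}-X^{:k:})(0,\cdot)]_Q$ is $O(q^{p/2}e^{-a\,d(Q)})$.*

**Proof.** Let $Y,Y'$ be the two fields whose powers are compared, with $Y'=0$ in bounds on a single power. They live in dimension $n=2$ or $4$, and their covariances have Fourier transforms bounded by $C(1+|\eta|)^{-n}$. By the Hausdorff–Young inequality, these covariances are bounded in $L^s$ as functions of one variable, for every $2\le s<\infty$.

In case 2, the three covariances of the pair $(Y,Y')$ differ by $O(N^{-n/s})$ in $L^s$. In case 3 we may assume $d(Q)\ge4$. Then $Z(z)-X(z)$ is the integral of $\xi$ against a kernel bounded by $Ce^{-m\,d(Q)/2}$. The kernels of $X$ and $Z$ are bounded in $L^1$, so the covariances differ pointwise by $O(e^{-m\,d(Q)/2})$.

Let $\varepsilon$ bound the differences of the covariances in the local $L^{ks}$ norm. Wick's formula and Hölder's inequality give, for test functions supported near the square or ball,
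$$\mathbb E\langle Y^{:k:}-Y'^{:k:},g\rangle^2\lesssim\varepsilon\|g\|_{L^1}\|g\|_{L^{s/(s-1)}}.$$
For a localized Littlewood–Paley kernel at scale $2^{-j}$, the right side is $O(\varepsilon2^{jn/s})$. Take $s>n/\kappa$. Gaussian hypercontractivity and Besov embedding then give the bounds.

For $Y=X(x,\cdot)$ and $Y'=X(x',\cdot)$, the same argument applies with $\varepsilon$ a positive power of $|x-x'|$. Kolmogorov's criterion gives the continuity. ∎

### 2.2 A priori bounds and barriers

We first consider, on open subsets of $\mathbb R^4$, the deterministic equation
$$-\Delta u+F(u)=0,\qquad F(u)=u^p+\sum_{k<p}a_ku^k,\qquad a_k\in\mathcal C^{-\kappa}_{\rm loc}. \tag{6}$$
A *subsolution* is a locally Lipschitz function $u$ such that
$$\int\nabla u\cdot\nabla\eta+\langle F(u),\eta\rangle\le0$$
for all compactly supported Lipschitz $\eta\ge0$. The pairing makes sense by (4). Supersolutions are defined by the opposite inequality. Solutions belong to $\mathcal C^{2-\kappa}_{\rm loc}$.

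For $L\ge1$ and $\ell=L^{-1/\gamma}$, the function $L^{-1}u(z_0+\ell\,\cdot)$ solves an equation of the same form, with coefficients $L^{k-p}a_k(z_0+\ell\,\cdot)$. By (5),
$$\|L^{k-p}a_k(z_0+\ell\,\cdot)\|_{\mathcal C^{-\kappa}}\lesssim L^{-1/2}\|a_k\|_{\mathcal C^{-\kappa}}. \tag{7}$$

The next lemma uses the rescaling method of [22]; see [8] for a general version for singular equations.

**Lemma 6.** *Let $u$ solve (6) in the ball $B_2$, and let $K=1+\max_k\|a_k\|_{\mathcal C^{-\kappa}(B_2)}$. Then $\|u\|_{\mathcal C^{2-\kappa}(B_1)}\le CK^C$.*

**Proof.** Suppose that $|u|\le L$ on a ball, with $L\ge1$. By (4) and interpolation, on that ball,
$$\|F(u)\|_{\mathcal C^{-\kappa}}\lesssim KL^p\big(1+\|u\|_{\mathcal C^{2-\kappa}}\big)^{1/2}.$$
The interior Schauder estimate and absorption bound the $\mathcal C^{2-\kappa}$ norm on a smaller ball by $C(KL)^C$. It therefore suffices to bound $u$ on $B_{3/2}$.

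We claim that there are $T,\varepsilon>0$ with the following property. No solution on $B_T$ whose coefficients have norm at most $\varepsilon$ satisfies both $|u|\le2^\gamma$ and $|u(0)|=1$. Otherwise the estimate just proved gives, by compactness, a bounded entire solution of $\Delta u=u^p$ with $|u(0)|=1$. At a maximum point of $u^2-\delta|z|^2$ we would have $2u^{p+1}\le\Delta u^2\le8\delta$. Hence $1\le(4\delta)^{2/(p+1)}$ for all $\delta>0$, which is false.

Now let $d(z)=7/4-|z|$, and let $z_0$ maximize $d^\gamma|u|$ on $\overline B_{7/4}$. Put $L=|u(z_0)|$; we may assume $L\ge1$. The rescaled function has modulus $1$ at the origin. It is bounded by $2^\gamma$ on the ball of radius $\frac12(d(z_0)^\gamma L)^{1/\gamma}$. By the claim and (7), either this radius is at most $T$ or $L\le CK^2$. In both cases $d(z_0)^\gamma L\le CK^2$. ∎

**Lemma 7.** *Let $F_0$ be as in (6), with bounded continuous coefficients $a_k^0$. Let $w\in C_b^2(\mathbb R^4)$ satisfy $-\Delta w+F_0(w)\ge b>0$ on an open set $O$. If*
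$$\delta=\max_k\|a_k-a_k^0\|_{\mathcal C^{-\kappa}(O)}$$
*is small enough, then (6) has a supersolution $w+g$ in $O$ with $\|g\|_{\mathcal C^{2-\kappa}}\lesssim\delta$. The constants depend only on $w$, $F_0$ and $b$. The same holds for subsolutions, with the inequality reversed.*

**Proof.** Extend $a_k-a^0_k$ to $e_k\in\mathcal C^{-\kappa}(\mathbb R^4)$ of norm at most $2\delta$. By (4), the equation
$$(1-\Delta)g=-\sum_ke_k(w+g)^k$$
can be solved by contraction in $\mathcal C^{2-\kappa}(\mathbb R^4)$, with $\|g\|_{\mathcal C^{2-\kappa}}\lesssim\delta$. In $O$ we then have
$$-\Delta(w+g)+F(w+g)=-\Delta w+F_0(w+g)-g\ge b-O(\delta).\qquad∎$$

Apply this after the rescaling (7), with $w=\pm1$ and $F_0(u)=u^p$. On any ball, and for all large $L$, we obtain a supersolution with values in $[L/2,2L]$ and a subsolution with values in $[-2L,-L/2]$.

**Lemma 8.** *The maximum of two subsolutions is a subsolution. Equation (6) has a solution on $\mathbb R^4$, and every subsolution on $\mathbb R^4$ lies below such a solution.*

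**Proof.** Let $u_1,u_2$ be subsolutions and put $\vartheta=\min\{(u_1-u_2)_+/\varepsilon,1\}$. Test the two inequalities with $\vartheta\eta$ and $(1-\vartheta)\eta$, and add them. Discarding the non-negative term $\int\eta\,\nabla(u_1-u_2)\cdot\nabla\vartheta$ gives
$$\int\big(\vartheta\nabla u_1+(1-\vartheta)\nabla u_2\big)\cdot\nabla\eta+\sum_{k\le p}\big\langle a_k,(\vartheta u_1^k+(1-\vartheta)u_2^k)\eta\big\rangle\le0,$$
where $a_p=1$. As $\varepsilon\to0$, we have $\vartheta\,(u_1-u_2)\to(u_1-u_2)_+$ in $W^{1,1}_{\rm loc}$. Since $u_1^k-u_2^k$ is a locally Lipschitz multiple of $u_1-u_2$, it follows that $\vartheta u_1^k+(1-\vartheta)u_2^k\to\max(u_1,u_2)^k$ in $W^{1,1}_{\rm loc}$. By (4) we may pass to the limit, which proves the first assertion.

Let $w$ be a subsolution near a closed ball $\overline B$. Choose $L$ so large that $|w|<L/3$ on $\overline B$ and there is a supersolution $\bar w\ge L/2$ near $\overline B$. For $u\in C^1(\overline B)$ put $Tu=\min(\max(u,w),\bar w)$, and solve
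$$-\Delta\tilde u=-F(Tu)\ \text{ in }B,\qquad \tilde u=L/3\ \text{ on }\partial B.$$
The function $Tu$ is bounded uniformly in $u$. Interpolation and (4) therefore give
$$\|\tilde u\|_{\mathcal C^{2-\kappa}(B)}\lesssim(1+\|u\|_{C^1})^{1/2},$$
with a constant independent of $u$. The map $u\mapsto\tilde u$ is continuous and compact on $C^1(\overline B)$, and it preserves a large ball. By Schauder's theorem it has a fixed point $u$.

The function $\eta=(w-u)_+$ has compact support in $B$, and $(w^k-(Tu)^k)\eta$ vanishes identically. Testing with $\eta$ gives $\int|\nabla\eta|^2\le0$, so $u\ge w$. In the same way $u\le\bar w$. Thus $u$ solves (6) in $B$.

Let $B$ increase to $\mathbb R^4$, and extract a limit using Lemma 6. Taking for $w$ a given entire subsolution proves the last assertion. Taking on each ball a large negative subsolution proves existence. ∎

### 2.3 Extremal strong solutions

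**Proposition 9.** *Equation (6) on $\mathbb R^4$ has a least solution $u_-$ and a greatest solution $u_+$. Either they coincide, or $u_-<u_+$ everywhere.*

*Consequently $\mathrm{Sol}(\xi)$ has extremal elements $\phi_\pm=X+v_\pm$, which are Euclidean covariant strong solutions. For unit balls $B$ and $q\ge2$,*
$$\big\|\,\|v_\pm\|_{\mathcal C^{2-\kappa}(B)}\big\|_{L^q(\mathbb P)}\le C_\lambda q^C, \tag{8}$$
*with $C_\lambda\le C\lambda^{-1/2}$ for $\lambda\le1$.*

**Proof.** By Lemmas 6 and 8, the entire solutions form a non-empty compact subset of $C^1_{\rm loc}$. Let $u_+$ maximize $\int\omega u$ on this set, where $\omega>0$ is a continuous weight decaying fast enough. For any solution $u$, Lemma 8 provides a solution above $\max(u,u_+)$. By maximality that solution equals $u_+$. Hence $u_+$ is the greatest solution, and $u_-$ is obtained symmetrically.

The difference $w=u_+-u_-\ge0$ solves $-\Delta w+aw=0$ for some $a\in\mathcal C^{-\kappa}_{\rm loc}$. The dichotomy follows from the Harnack inequality [11, Theorem 8.20].

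By Lemma 6, $u_+(z)$ is an upper semicontinuous function of the coefficients, and $u_-(z)$ is lower semicontinuous. Both are therefore measurable. They are covariant because they are characterized by their extremality.

Finally, $u=\lambda^{1/(p-1)}v$ turns (2) into (6). The coefficients $a_k$ are linear combinations of $1,X,\dots,X^{:p:}$, with weights that are bounded for $\lambda\le1$. Lemmas 5 and 6 give (8). ∎

## 3 Dimensional reduction without convexity

In this section $E$ is any finite-dimensional Euclidean space and $A$ is a positive definite symmetric operator on $E$. We write $d_A$ for the quadratic Wasserstein distance associated with the norm $\|\cdot\|_A$, and $\zeta$ for an $E$-valued white noise on $\mathbb R^2$. For a potential $W$, let $\mu_W$ be the probability measure with density proportional to
$$\exp\big(-4\pi(\tfrac14\|f\|_A^2+W(f))\big).$$

We use the following case of [1, Theorem 4]. A proof is included in the appendix.

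**Theorem 10.** *Let $W$ be smooth and convex, with bounded derivatives of every order at least one. Then*
$$-\Delta\psi+\tfrac12A\psi+\nabla W(\psi)=\zeta$$
*has a continuous solution that is a measurable, translation covariant function of $\zeta$, and $\psi(0)$ has law $\mu_W$.*

The next theorem assumes neither convexity nor uniqueness. Its constant does not depend on $E$.

**Theorem 11.** *Let $U$ be a polynomial on $E$ that is bounded from below. Let $(\phi,\zeta,r)$ be jointly stationary, with $\phi$ and $r$ continuous, and suppose that*
$$-\Delta\phi+\tfrac12A\phi+\nabla U(\phi)=\zeta+r.$$
*Assume that $f=\phi(0)$ has all moments and that $r(0)$ is square integrable. Put*
$$\mathcal R(w)=U(f+w)-U(f)-\langle\nabla U(f),w\rangle.$$
*Suppose there are a convex function $G:E\to[0,\infty)$, a constant $\Gamma\ge1$ and a random variable $D\ge0$ such that, almost surely,*
$$G(w)-D\le\mathcal R(w)\le\Gamma G(w)+D\qquad\text{for all }w\in E. \tag{9}$$
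*Then*
$$d_A(\operatorname{Law}f,\mu_U)^2\le32\,\Gamma\,\Theta,\qquad \Theta:=\mathbb ED+\mathbb E\|r(0)\|_{A^{-1}}^2.$$

**Proof.** We may assume $\Theta<\infty$. Let $U^{**}$ be the largest convex minorant of $U$. It is the supremum of countably many affine functions $l_i$. Define
$$W_j=j^{-1}\log\Big(j^{-1}\sum_{i\le j}e^{jl_i}\Big).$$
These functions satisfy the assumptions of Theorem 10, obey $l_1-1\le W_j\le U^{**}$, and converge pointwise to $U^{**}$. By dominated convergence,
$$\eta_j:=\mu_{W_j}(U^{**}-W_j)\longrightarrow0.$$
Fix $j$ and write $W=W_j$ and $\eta=\eta_j$. Let $\psi$ be the solution given by Theorem 10, driven by the same noise $\zeta$, and put $w=\psi-\phi$. All fields below are evaluated at the origin.

*Comparison of the two solutions.* The lower bound in (9) exhibits a convex minorant of $U$. Hence
$$U^{**}(\psi)\ge U(f)+\langle\nabla U(f),w\rangle+G(w)-D. \tag{10}$$
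Convexity of $W$ and the inequality $W\le U$ give $\langle\nabla W(\psi),w\rangle\ge W(\psi)-U(f)$. Combining this with (10),
$$\langle\nabla W(\psi)-\nabla U(f),w\rangle\ge G(w)-D-(U^{**}-W)(\psi). \tag{11}$$

The stationary field $w$ satisfies
$$-\Delta w+\tfrac12Aw+\nabla W(\psi)-\nabla U(\phi)=-r.$$
Both $w$ and $\Delta w$ are square integrable, so $\mathbb E\langle-\Delta w,w\rangle\ge0$. Indeed, after mollification this expectation equals $\mathbb E|\nabla w|^2$, and the mollifications converge in $L^2(\mathbb P)$. Pair the equation with $w$, use (11), and recall that $\psi$ has law $\mu_W$. Since $|\langle r,w\rangle|\le\|r\|_{A^{-1}}^2+\frac14\|w\|_A^2$, we obtain
$$\tfrac14\mathbb E\|w\|_A^2+\mathbb EG(w)\le\Theta+\eta. \tag{12}$$
In particular, $d_A(\operatorname{Law}f,\mu_W)^2\le4(\Theta+\eta)$.

*Comparison of the two measures.* Since $U\ge W$, Jensen's inequality gives
$$\operatorname{Ent}(\mu_U|\mu_W)=-4\pi\mu_U(U-W)-\log\mu_W\big(e^{-4\pi(U-W)}\big)\le4\pi\mu_W(U-W).$$
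The Hessian of minus the log-density of $\mu_W$ is at least $2\pi A$. Talagrand's inequality for uniformly log-concave measures [18] therefore gives
$$d_A(\mu_U,\mu_W)^2\le\pi^{-1}\operatorname{Ent}(\mu_U|\mu_W)\le4\,\mathbb E(U-W)(\psi).$$
By (10) and the upper bound in (9),
$$(U-U^{**})(\psi)\le\mathcal R(w)-G(w)+D\le\Gamma G(w)+2D.$$
Together with (12), this yields
$$d_A(\mu_U,\mu_W)^2\le4\eta+4\Gamma(\Theta+\eta)+8\Theta.$$
Apply the triangle inequality and let $j\to\infty$. The resulting bound is $(24+8\Gamma)\Theta\le32\Gamma\Theta$. ∎

Note that the theorem requires no estimate on the Gibbs measure $\mu_U$. Condition (9) is checked only at the value of the solution.

## 4 The convexity defect of Wick polynomials

We return to $E=E_M$ and $A=m^2-\Delta_y$. Put $U=S-\frac14\|\cdot\|_A^2$, so that $\mu_U=\nu_{R,M}$. At a point $f\in E_M$,
$$\mathcal R(w)=\tfrac14\|w\|_A^2+\frac\lambda{p+1}\int w^{p+1}+\lambda\sum_{j=2}^{p}\frac1{j!}\big\langle P^{(j)}_{\sigma_M}(f),w^j\big\rangle. \tag{13}$$
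Set
$$\mathcal E(w)=\|w\|_A^2+\|w\|_{L^{p+1}}^{p+1},\qquad\theta=2(p+1).$$
Given a second smooth function $\tilde f$ on $\mathbb T_R$ and a number $\sigma\ge0$, define
$$K_Q=\max_{2\le j\le p}\big[P_{\sigma_M}^{(j)}(f)\big]_Q,\qquad \delta_Q=\max_{2\le j\le p}\big[P_{\sigma_M}^{(j)}(f)-P_\sigma^{(j)}(\tilde f)\big]_Q.$$
Sums over $Q$ run over the $R^2$ squares of the torus.

**Lemma 12.** *The following bounds hold for all $w\in E_M$, uniformly in $R$ and $M$.*

*(a) For every $\lambda>0$,*
$$c_\lambda\mathcal E(w)-D\le\mathcal R(w)\le C_\lambda\mathcal E(w)+D,\qquad D=C_\lambda\sum_QK_Q^\theta.$$

*(b) There is $c_0\in(0,1)$ such that, if $\lambda\le1$, $\lambda(1+\sigma)^{1/\gamma}\le c_0$ and $N\ge1$, then*
$$c_0\lambda\mathcal E(w)-D\le\mathcal R(w)\le CN\mathcal E(w)+D,$$
*where*
$$D=C\sum_Q\big(\delta_Q^\theta\mathbf 1_{\delta_Q>c_0}+K_Q^\theta\mathbf 1_{K_Q>N}\big).$$

**Proof.** Let $(\chi_Q)$ be a smooth partition of unity made of translates of one function, with $\chi_Q$ supported in $Q^*$. Put
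$$\mathcal E_Q=\|w\|_{H^1(Q^*)}^2+\|w\|_{L^{p+1}(Q^*)}^{p+1},$$
so that $\sum_Q\mathcal E_Q\lesssim\mathcal E(w)$. In two dimensions $H^1(Q^*)$ embeds in every $L^s(Q^*)$ with $s<\infty$. Hence, for $2\le j\le p$,
$$\|\chi_Qw^j\|_{W^{1,1}}\lesssim\mathcal E_Q^{j/2},\qquad\|\chi_Qw^j\|_{L^1}\lesssim\mathcal E_Q^{j/(p+1)}.$$
Our choice of $\kappa$ gives $\frac{j(1-\kappa)}{p+1}+\frac{j\kappa}2\le1-\frac1\theta$. Use the first bound alone when $\mathcal E_Q\le1$, and both bounds when $\mathcal E_Q>1$. Then (4) yields
$$|\langle a,\chi_Qw^j\rangle|\lesssim[a]_Q\min\big(\mathcal E_Q,\mathcal E_Q^{1-1/\theta}\big).$$
Fix $t>0$, and apply Young's inequality on the squares where $[a]_Q>t$. We obtain
$$|\langle a,w^j\rangle|\le Ct\,\mathcal E(w)+Ct^{1-\theta}\sum_Q[a]_Q^\theta\mathbf 1_{[a]_Q>t}. \tag{14}$$
Inserting (14) in (13) with $t$ small, depending on $\lambda$, proves (a). Taking $t=N$ proves the upper bound in (b).

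For the lower bound in (b), note that $P''_\sigma$ has leading coefficient $p$, and its coefficient of $s^i$ is $O((1+\sigma)^{(p-1-i)/2})$. Therefore
$$P_\sigma''(s)\ge s^{p-1}-C(1+\sigma)^{1/\gamma}.$$
Since $p-1$ is even, $b:=\inf_s\int_0^1(1-\tau)(s+\tau)^{p-1}d\tau$ is positive. Taylor's formula gives, for all real $s$ and $w$,
$$P_\sigma(s+w)-P_\sigma(s)-P_\sigma'(s)w\ge b\,w^{p+1}-C(1+\sigma)^{1/\gamma}w^2. \tag{15}$$
In (13), replace $P_{\sigma_M}^{(j)}(f)$ by $P_\sigma^{(j)}(\tilde f)$. Apply (15) with $s=\tilde f(y)$, and estimate the error of the replacement by (14) with $t=c_0$. This gives
$$\mathcal R(w)\ge\tfrac14\|w\|_A^2-Cc_0\|w\|_{L^2}^2+\lambda b\|w\|_{L^{p+1}}^{p+1}-Cc_0\lambda\mathcal E(w)-Cc_0^{1-\theta}\sum_Q\delta_Q^\theta\mathbf 1_{\delta_Q>c_0}.$$
Here $C$ does not depend on $c_0$. Since $m^2\|w\|_{L^2}^2\le\|w\|_A^2$, it remains to choose $c_0$ small. ∎

## 5 Removal of the cut-offs

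**Proof of Theorem 1.** In Steps 1–4, $v$ denotes either $v_+$ or $v_-$, and $\phi=X+v$.

*Step 1: an approximate solution on the torus.* Choose $\chi\in C_c^\infty(\Lambda)$ that vanishes within distance $1$ of $\partial\Lambda$ and equals $1$ at distance at least $2$. We take its derivatives bounded uniformly in $R$. Let $v^R$ be the periodic extension in $y$ of $\chi(y)v(x,y)$, and set
$$\phi^R=Z+v^R,\qquad\phi^{R,M}=\Pi_M\phi^R.$$
We regard $\phi^{R,M}$ as an $E_M$-valued field in the variable $x$. By (2),
$$-\Delta_x\phi^{R,M}+\nabla S(\phi^{R,M})=\Pi_M\xi^R+r,$$
where
$$r=\Pi_M\Big(\lambda P'_{\sigma_M}(\phi^{R,M})-\lambda\chi\,{:}P'(X+v){:}-2\nabla\chi\cdot\nabla_yv-v\Delta\chi\Big).$$
The field $\Pi_M\xi^R$ is an $E_M$-valued white noise. All these fields are jointly stationary in $x$, and the continuity and moment assumptions of Theorem 11 follow from Lemma 5 and (8).

For any function $g$, any $j$ and any finite $M'$,
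$$P^{(j)}_{\sigma_{M'}}(Z_{M'}+g)=\sum_k\frac1{k!}Z_{M'}^{:k:}P^{(j+k)}(g). \tag{16}$$
Moreover $\mathcal C^{2-\kappa}\subset H^{7/4}\subset\mathcal C^{1/2}$ on $\mathbb T_R$. By (8) and dominated convergence, for fixed $R$,
$$\Pi_Mv^R(0,\cdot)\to v^R(0,\cdot)\quad\text{in }L^q(\mathbb P;\mathcal C^{1/2}(\mathbb T_R)),\qquad q<\infty. \tag{17}$$
By (4), (16), (17) and Lemma 5, the expression inside the projection in $r(0)$ converges in $L^2(\mathbb P;\mathcal C^{-\kappa})$ to
$$r^R=\lambda{:}P'(Z+v^R){:}-\lambda\chi\,{:}P'(X+v){:}-2\nabla\chi\cdot\nabla_yv-v\Delta\chi,$$
evaluated at $x=0$.

On $Q^*$, when $d(Q)\ge3$, this limit equals $\lambda\sum_k(Z^{:k:}-X^{:k:})P^{(k+1)}(v)/k!$. On the other squares it has uniformly bounded moments. So Lemma 5 and (8) give $\mathbb E[r^R]_Q^2\le C_\lambda e^{-2a\,d(Q)}$ for all $Q$. By (4), $\|\cdot\|_{A^{-1}}^2\lesssim\sum_Q[\,\cdot\,]_Q^2$. Hence
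$$\limsup_{M\to\infty}\mathbb E\|r(0)\|_{A^{-1}}^2\le C_\lambda R. \tag{18}$$

*Step 2: the defect.* Suppose first that $\lambda$ is small, and put $N=\exp(c_1\lambda^{-\gamma})$. We have $\sigma_N\le C(1+\log N)$ uniformly in $R$. We can therefore fix $c_1>0$ so that $\lambda(1+\sigma_N)^{1/\gamma}\le c_0$ for all small $\lambda$.

Apply Lemma 12(b), for $M\ge N$, with
$$f=Z_M(0,\cdot)+\Pi_Mv^R(0,\cdot),\qquad\tilde f=Z_N(0,\cdot)+\Pi_Mv^R(0,\cdot),\qquad\sigma=\sigma_N.$$
By (4), (16), (17), Lemma 5 and (8), for every $q\ge2$,
$$\limsup_{M\to\infty}\|\delta_Q\|_{L^q(\mathbb P)}\le(Cq/\lambda)^CN^{-a},\qquad\limsup_{M\to\infty}\|K_Q\|_{L^q(\mathbb P)}\le(Cq/\lambda)^C. \tag{19}$$
Take $q=N^{c_2}$, with $c_2>0$ small. Since $1/\lambda$ is a constant times a power of $\log N$, for small $\lambda$ the two right sides in (19) are at most $e^{-2}c_0$ and $e^{-2}N$ respectively. Also $q\ge\theta$, so
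$$\delta_Q^\theta\mathbf 1_{\delta_Q>c_0}\le(\delta_Q/c_0)^q,\qquad K_Q^\theta\mathbf 1_{K_Q>N}\le N^\theta(K_Q/N)^q.$$
It follows that
$$\limsup_{M\to\infty}\mathbb ED\le CR^2N^\theta e^{-2q}.$$

Now use Theorem 11 with $G=c_0\lambda\mathcal E$ and $\Gamma=CN/\lambda$. Together with (18), it gives
$$\limsup_{M\to\infty}d_A\big(\operatorname{Law}\phi^{R,M}(0),\nu_{R,M}\big)^2\le\varepsilon_\lambda R^2+C_\lambda R, \tag{20}$$
where, for small $\lambda$,
$$\varepsilon_\lambda=\exp(-N^{c_2})=\exp\big(-\exp(c_1c_2\lambda^{-\gamma})\big).$$
For arbitrary $\lambda$, use Lemma 12(a) instead. Then (20) holds with some finite $\varepsilon_\lambda$ independent of $R$.

*Step 3: the limit $M\to\infty$.* Choose an optimal coupling in (20), and attach $\xi$ to it by conditioning on $\phi^{R,M}(0)$. The difference between the two coupled fields is bounded in $L^2(\mathbb P;H^1(\mathbb T_R))$, hence tight in $L^2(\mathbb T_R)$. Also $\phi^{R,M}(0)\to\phi^R(0,\cdot)$ in $H^{-1}$, and $\nu_{R,M}\to\nu_R$.

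Pass to a subsequential limit in law and use lower semicontinuity of the norm. We obtain a coupling of $\xi$ with a field $h^R$ such that
$$\phi^R(0,\cdot)+h^R\ \text{ has law }\nu_R,\qquad\mathbb E\|h^R\|_A^2\le\varepsilon_\lambda R^2+C_\lambda R.$$

*Step 4: the limit $R\to\infty$.* Translate all fields in $y$ by an independent uniform point of $\Lambda$. This preserves $\nu_R$. By covariance, it also preserves the joint law of $(\xi,\phi(0,\cdot))$. For every unit square $Q$, with or without integer corners, the translate of $h^R$ satisfies
$$\mathbb E\|h^R\|_{H^1(Q)}^2\le C\varepsilon_\lambda+C_\lambda/R.$$

With probability tending to one, the translate of a given bounded set lies in $\Lambda$ at distance at least $\sqrt R$ from the boundary. There $\phi^R-\phi=Z-X$. By Lemma 5, the translate of $(\phi^R-\phi)(0,\cdot)$ therefore tends to zero in probability in $H^{-1}_{\rm loc}$.

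This proves that $(\nu_R)$ is tight. Along any sequence with $\nu_R\to\nu$, we may extract a joint limit in law. For each choice of sign we obtain a coupling with
$$\Phi=\phi_\pm(0,\cdot)+h_\pm\ \text{ of law }\nu,\qquad\mathbb E\|h_\pm\|_{H^1(Q)}^2\le C\varepsilon_\lambda. \tag{21}$$

*Step 5: all solutions.* We keep the coupling associated with $\phi_+$. Any two solutions differ by a $C^1$ function, so the first assertion of the theorem follows.

Let $\lambda$ be small, and take expectations in (21) against a fixed test function of integral one. Since $v_\pm$ is stationary and $X$ is centred, both $\mathbb Ev_+(0)$ and $\mathbb Ev_-(0)$ lie within $C\varepsilon_\lambda^{1/2}$ of the same mean under $\nu$. Hence
$$\mathbb E(v_+-v_-)(0)\le C\varepsilon_\lambda^{1/2}.$$
By the Cauchy–Schwarz inequality and (8),
$$\mathbb E(v_+-v_-)(0)^2\le\big(\mathbb E(v_+-v_-)(0)\big)^{1/2}\big(\mathbb E(v_+-v_-)(0)^3\big)^{1/2}\le C\lambda^{-3/4}\varepsilon_\lambda^{1/4}.$$
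Every solution lies between $\phi_-$ and $\phi_+$, and therefore
$$\sup_{\phi\in\mathrm{Sol}(\xi)}\|\Phi-\phi(0,\cdot)\|_{L^2(Q)}\le\|h_+\|_{L^2(Q)}+\|(v_+-v_-)(0,\cdot)\|_{L^2(Q)}.$$
The required estimate follows, with any $c<c_1c_2$ and $\lambda_0$ small enough. ∎

## 6 Non-uniqueness

Let $H(t)=e^{-\partial^2/2}t^p$ be the monic Hermite polynomial of degree $p$. We first find a condition on a bounded region that separates the extremal solutions, whatever the coefficients are elsewhere.

**Lemma 13.** *There are $h\in C_c^\infty(\mathbb R^4)$, a ball $B'$ and $\delta_1>0$ with the following property. If the coefficients of $F$ are within $\delta_1$, in $\mathcal C^{-\kappa}(B')$, of those of $F_0(u)=H(u)-h$, then the extremal solutions of (6) satisfy $u_+(0)-u_-(0)\ge\delta_1$.*

**Proof.** Write $\mathcal N(w)=-\Delta w+H(w)$ and $\Psi(s,g)=\frac12\int_{-1}^1H'(s+\tau g)\,d\tau$. We construct smooth radial functions $s$ and $g$, with $g(0)<0$, such that
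$$\tfrac12\big(\mathcal N(s+g)-\mathcal N(s-g)\big)=-\Delta g+\Psi(s,g)g>0\quad\text{on }\mathbb R^4. \tag{22}$$
Since $H'(t)\ge t^{p-1}-C$, Jensen's inequality gives $\Psi(s,g)\ge s^{p-1}-C$. Since $H$ has $p\ge3$ distinct real zeros, there are $s_0\in\mathbb R$ and $b,\delta>0$ such that $\Psi(s_0,g)\le-2b$ for $|g|\le\delta$.

Let $J$ be the smooth radial solution of $-\Delta J=bJ$ with $J(0)=1$. It satisfies $|J|\le1$ and decreases strictly until its first minimum, which is negative. For small $\varepsilon>0$, put
$$g=-\tfrac\delta2(J+\varepsilon).$$
This function is negative for $|z|<r_1$, for some $r_1>0$, and is positive just beyond $r_1$. It satisfies $|g|\le\delta$ and $-\Delta g=bg+b\delta\varepsilon/2$. We treat three regions.

- For $|z|\le r_1$, take $s=s_0$. The expression in (22) is then at least $b|g|+b\delta\varepsilon/2$.
- For $r_1\le|z|\le r_2$, it is at least $b\delta\varepsilon/2-Cg$, whatever the value of $s$. This is positive if $r_2>r_1$ is close enough to $r_1$.
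- Beyond $r_2$, continue $g$ as a smooth positive function equal to $e^{|z|}$ for large $|z|$. Then $\Delta g\le C'g$ in this region. Take $s=s_1$ there, with $s_1$ so large that $\Psi(s_1,\cdot)>C'$.

Letting $s$ pass smoothly from $s_0$ to $s_1$ in the middle region proves (22).

Put $w_1=s-g$ and $w_2=s+g$. As $|z|\to\infty$, we have $\mathcal N(w_1)\to-\infty$ and $\mathcal N(w_2)\to+\infty$. Cutting off their average far away, we obtain $h\in C_c^\infty$ with
$$\mathcal N(w_1)<h<\mathcal N(w_2)\quad\text{on }\mathbb R^4.$$

By Lemma 6 there is $L_0$ such that $|u|\le L_0$ on any unit ball, whenever the coefficients are within $1$ of those of $F_0$ on the concentric ball of radius $2$. Choose $\rho>r_2$ with $g\ge|s_1|+L_0+2$ on $\partial B_\rho$, and let $B'=B_{\rho+3}$.

Apply Lemma 7 to $w_1$ and $w_2$, cut off outside $B'$. For $\delta_1$ small, it gives a subsolution $\tilde w_1$ and a supersolution $\tilde w_2$ in $B_{\rho+1}$, with
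$$|\tilde w_i-w_i|\le\min(1,|g(0)|/2).$$
Near $\partial B_\rho$ we have $\tilde w_1<u_+$. Consider the function equal to $\max(u_+,\tilde w_1)$ in $B_\rho$ and to $u_+$ outside. By Lemma 8 it is an entire subsolution, so it lies below $u_+$. Thus $u_+(0)\ge\tilde w_1(0)$. Symmetrically, $u_-(0)\le\tilde w_2(0)$. Since $w_1(0)-w_2(0)=2|g(0)|$, we conclude that $u_+(0)-u_-(0)\ge|g(0)|$. Decreasing $\delta_1$ if necessary finishes the proof. ∎

**Proof of Theorem 2.** Existence and covariance of $\phi_\pm$ were proved in Proposition 9. For large $N$, set
$$\sigma=\mathbb EX_{\le N}(0)^2=\frac{\log N}{8\pi^2}+O(1),\qquad\ell^{-2}=\lambda\sigma^{1/\gamma},\qquad h_N=\sigma^{1/2}\ell^{-2}h(\cdot/\ell).$$

*The shifted equation.* Wick powers transform by the binomial formula under a smooth shift of the noise. Hence $\mathrm{Sol}(\xi+h_N)$ consists of the fields $X+v$ that solve (2) with right side $h_N$. In terms of $u=\sigma^{-1/2}v(\ell\,\cdot)$, that equation reads
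$$-\Delta u+m^2\ell^2u+\sigma^{-p/2}\sum_{k=0}^p\frac1{k!}X_{>N}^{:k:}(\ell\,\cdot)\,P_\sigma^{(k+1)}\big(X_{\le N}(\ell\,\cdot)+\sigma^{1/2}u\big)=h. \tag{23}$$
Coefficient by coefficient,
$$\sigma^{-(p-k)/2}P_\sigma^{(k+1)}(\sigma^{1/2}t)=H^{(k)}(t)+O(\sigma^{-1/2}).$$

Consider the independent events
$$\mathcal A_1=\big\{\|X_{\le N}\|_{C^1(B_1)}\le1\big\},\qquad\mathcal A_2=\Big\{\max_{1\le k\le p}\|X_{>N}^{:k:}\|_{\mathcal C^{-\kappa}(B_1)}\le\ell^\kappa\Big\}.$$
Suppose that $\ell\le1$ and $\ell B'\subset B_1$. On $\mathcal A_1\cap\mathcal A_2$, (4) and (5) show that the coefficients of (23) are within $C(\ell^2+\sigma^{-1/2})$ of those of $H(u)-h$, in $\mathcal C^{-\kappa}(B')$. By Lemma 5, $\mathbb P(\mathcal A_2^c)\le CN^{-a}\ell^{-\kappa}$.

For every $\lambda>0$ we can therefore choose $N$ so large that Lemma 13 applies on $\mathcal A_1\cap\mathcal A_2$ and $\mathbb P(\mathcal A_2)\ge\frac12$. For $\lambda\le1$ we may take
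$$\log N=C_1\lambda^{-\gamma},$$
with $C_1$ large and independent of $\lambda$. Indeed, in that case $\sigma\asymp C_1\lambda^{-\gamma}$ and $\ell^{-2}\asymp C_1^{1/\gamma}$, while $N\ge e^{C_1}$.

*The probability of $\mathcal A_1$.* By Sobolev embedding, $\|X_{\le N}\|_{C^2(B_1)}\le N^C$ with probability at least $\frac12$. The ball of radius $L\ge1$ in $C^2(B_1)$ is covered by at most $\exp(CL^4)$ unit balls of $C^1(B_1)$ [15]. By Anderson's inequality [7], each of these has probability at most $\mathbb P(\mathcal A_1)$. Hence $\mathbb P(\mathcal A_1)\ge\exp(-N^C)$, after increasing $C$.

*Conclusion.* Let $\mathcal A$ be the set of noises for which $(\phi_+-\phi_-)(0)\ge\delta_1\sigma^{1/2}$. We have shown that
$$\mathbb P(\xi+h_N\in\mathcal A)\ge\tfrac12\exp(-N^C).$$
Since $\|h_N\|_{L^2}^2=\sigma\|h\|_{L^2}^2$, the Cameron–Martin formula and the Cauchy–Schwarz inequality give
$$\mathbb P(\xi\in\mathcal A)\ge e^{-\sigma\|h\|_{L^2}^2}\,\mathbb P(\xi+h_N\in\mathcal A)^2\ge\exp(-N^{C'}).$$
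This proves the lower bound for $\lambda\le1$.

For every $\lambda>0$, the translation invariant event $\{\phi_+\not\equiv\phi_-\}$ thus has positive probability. White noise is ergodic, so this event has probability one. Proposition 9 then gives strict positivity everywhere. ∎

**Proof of Corollary 3.** Any weak solution can be joined to the coupling of Theorem 1 by conditioning on $\xi$. This gives the upper bound on $\mathfrak d(\lambda)$.

The means of $\langle\phi_+(0,\cdot),g\rangle$ and $\langle\phi_-(0,\cdot),g\rangle$ differ by $\mathbb E(\phi_+-\phi_-)(0)$. One of them is therefore at least half this distance from the mean of $\langle\Phi,g\rangle$. Theorem 2 gives the lower bound on $\mathfrak d(\lambda)$.

If $P$ is even, then $\nu$ is symmetric, whereas $\mathbb Ev_+(0)=-\mathbb Ev_-(0)>0$. So neither trace has law $\nu$. ∎

## Appendix. The convex case

We prove Theorem 10 by Gaussian integration by parts. The computation is the probabilistic form of a supersymmetric Ward identity. See [17] for the Malliavin derivative $\mathrm D$.

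Put $\Sigma=\frac14\|\cdot\|_A^2+W$, so that $0<a\le\nabla^2\Sigma\le b$ for some constants $a<b$. Define $\psi_0=0$ and
$$\psi_{n+1}=(b-\Delta)^{-1}\big(\zeta+b\psi_n-\nabla\Sigma(\psi_n)\big).$$
The map $f\mapsto bf-\nabla\Sigma(f)$ is $(b-a)$-Lipschitz, and the kernel of $(b-\Delta)^{-1}$ is positive with mass $1/b$. The stationary fields $\psi_n$ therefore converge in every $L^q(\mathbb P)$, at each point, to a covariant solution $\psi$. By elliptic regularity $\psi$ has a continuous version.

By induction, $|\mathrm D_{x'}\psi_n(x)|$ is bounded by the Green function of $a-\Delta$ at $x-x'$, which is square integrable. Hence $\psi(x)$ is Malliavin differentiable. Its derivative is the kernel of the symmetric operator
$$\mathcal G=(\mathcal M-\Delta)^{-1},\qquad\mathcal M=\nabla^2\Sigma(\psi).$$
This kernel decays exponentially. For $i=1,2$ and any constant vector $e\in E$,
$$2\,\mathcal G\partial_i\mathcal G=\mathcal Gx_i-x_i\mathcal G,\qquad\mathcal G(\mathcal Me)=e. \tag{24}$$

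Let $Y_1,Y_2\in\mathbb D^{1,2}$, with $\mathrm DY_2\in L^2(\mathbb P;H^1)$, and let $\mathbf e_i$ be the $i$-th unit vector of $\mathbb R^2$. Expansion in Wiener chaos gives
$$\frac d{ds}\Big|_{s=0}\mathbb E\big[Y_1(\zeta)\,Y_2(\zeta(\cdot+s\mathbf e_i))\big]=-\mathbb E\langle\mathrm DY_1,\partial_i\mathrm DY_2\rangle.$$
Take $Y_1=F(\psi(0))$ with $F\in C_c^\infty(E)$, and $Y_2=\int k_i\,\partial_e\Sigma(\psi)\,dx$ with $k\in C_c^\infty(\mathbb R^2;\mathbb R^2)$. Then $\mathrm DY_2=\mathcal G(k_i\mathcal Me)$. Summing over $i$ and using the first identity in (24), we find
$$\mathbb E\Big[F(\psi(0))\int(\operatorname{div}k)\,\partial_e\Sigma(\psi)\,dx\Big]=\tfrac12\,\mathbb E\big\langle\nabla F(\psi(0)),\mathcal G\big((x\cdot k)\mathcal Me\big)(0)\big\rangle. \tag{25}$$

Let $\chi$ be a smooth radial cut-off equal to $1$ near the origin, and choose
$$k(x)=\frac{x}{2\pi|x|^2}\big(\chi(\varepsilon x)-\chi(x/\varepsilon)\big).$$
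Then $\operatorname{div}k$ is the difference of two kernels of mass one, at scales $\varepsilon$ and $1/\varepsilon$. Also $x\cdot k\to1/(2\pi)$ boundedly, away from the origin.

Taking expectations in the equation shows that $\mathbb E\nabla\Sigma(\psi(0))=0$. By the mean ergodic theorem, the kernel at scale $1/\varepsilon$ contributes nothing to (25) in the limit. Letting $\varepsilon\to0$ and using the second identity in (24), we obtain
$$4\pi\,\mathbb E\big[F(\psi(0))\,\partial_e\Sigma(\psi(0))\big]=\mathbb E\,\partial_eF(\psi(0)).$$
Thus $e^{4\pi\Sigma}\operatorname{Law}\psi(0)$ has zero distributional gradient. The law of $\psi(0)$ is therefore $\mu_W$. ∎

## References

[1] S. Albeverio, F. C. De Vecchi and M. Gubinelli. Elliptic stochastic quantization. *Ann. Probab.* 48 (2020), 1693–1741.

[2] S. Albeverio, F. C. De Vecchi and M. Gubinelli. The elliptic stochastic quantization of some two dimensional Euclidean QFTs. *Ann. Inst. H. Poincaré Probab. Statist.* 57 (2021), 2372–2414.

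[3] H. Bahouri, J.-Y. Chemin and R. Danchin. *Fourier Analysis and Nonlinear Partial Differential Equations.* Springer, 2011.

[4] N. Barashkov and F. C. De Vecchi. Elliptic stochastic quantization of Sinh-Gordon QFT. *Stoch. Partial Differ. Equ. Anal. Comput.* (2025). arXiv:2108.12664.

[5] N. Barashkov, T. S. Gunaratnam and M. Hofstetter. Multiscale coupling and the maximum of $P(\phi)_2$ models on the torus. *Comm. Math. Phys.* 404 (2023).

[6] A. Blessing, N. Perkowski and C. Zhu. Renormalization destroys a finite time bifurcation in the $\Phi^4_2$ equation. arXiv:2602.08460.

[7] V. I. Bogachev. *Gaussian Measures.* American Mathematical Society, 1998.

[8] I. Chevyrev and M. Gubinelli. Large field problem in coercive singular PDEs. arXiv:2510.20716.

[9] K. Chouk and P. K. Friz. Support theorem for a singular SPDE: the case of gPAM. *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018), 202–219.

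[10] G. Da Prato and A. Debussche. Strong solutions to the stochastic quantization equations. *Ann. Probab.* 31 (2003), 1900–1916.

[11] D. Gilbarg and N. S. Trudinger. *Elliptic Partial Differential Equations of Second Order.* Springer, 2001.

[12] J. Glimm, A. Jaffe and T. Spencer. The Wightman axioms and particle structure in the $P(\varphi)_2$ quantum field model. *Ann. of Math.* 100 (1974), 585–632.

[13] M. Gubinelli and M. Hofmanová. Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space. *Comm. Math. Phys.* 368 (2019), 1201–1266.

[14] A. Klein, L. J. Landau and J. F. Perez. Supersymmetry and the Parisi–Sourlas dimensional reduction: a rigorous proof. *Comm. Math. Phys.* 94 (1984), 459–482.

[15] A. N. Kolmogorov and V. M. Tikhomirov. $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. *Uspekhi Mat. Nauk* 14 (1959), 3–86.

[16] J.-C. Mourrat and H. Weber. Global well-posedness of the dynamic $\Phi^4$ model in the plane. *Ann. Probab.* 45 (2017), 2398–2476.

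[17] D. Nualart. *The Malliavin Calculus and Related Topics.* Second edition, Springer, 2006.

[18] F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173 (2000), 361–400.

[19] G. Parisi and N. Sourlas. Random magnetic fields, supersymmetry, and negative dimensions. *Phys. Rev. Lett.* 43 (1979), 744–745.

[20] G. Parisi and N. Sourlas. Supersymmetric field theories and stochastic differential equations. *Nuclear Phys. B* 206 (1982), 321–332.

[21] G. Parisi and Y. S. Wu. Perturbation theory without gauge fixing. *Sci. Sinica* 24 (1981), 483–496.

[22] P. Poláčik, P. Quittner and P. Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. *Duke Math. J.* 139 (2007), 555–579.

[23] B. Simon. *The $P(\phi)_2$ Euclidean (Quantum) Field Theory.* Princeton University Press, 1974.

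[24] P. Tsatsoulis and H. Weber. Spectral gap for the stochastic quantization equation on the 2-dimensional torus. *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018), 1204–1249.
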